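\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{ques}[prop]{Question}
\numberwithin{equation}{section}
\def\TT{{\mathbb T}}\def\RR{{\mathbb R}}\def\ZZ{{\mathbb Z}}
\def\DD{{\mathbb D}}\def\SSS{{\mathbb S}}
\def\cO{{\mathcal O}}\def\cU{{\mathcal U}}\def\cV{{\mathcal V}}
\def\cW{{\mathcal W}}\def\cR{{\mathcal R}}\def\cG{{\mathcal G}}
\def\Diff{\mathrm{Diff}}\def\id{\mathrm{id}}
\def\drop{\mathrm{drop}}\def\diag{\mathrm{diag}}

\title[Irrational rotations as generic classes]{Irrational rotations as chain recurrence classes of $C^1$-generic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On every closed manifold of dimension at least three there is a non-empty open set of $C^1$-diffeomorphisms in which a generic element has uncountably many Lyapunov stable chain recurrence classes that are Jordan curves carrying an irrational rotation. For every solenoid, the same diffeomorphism has uncountably many Lyapunov stable classes on which it is a minimal translation of that solenoid. In particular, aperiodic classes of generic diffeomorphisms can be connected. This answers a question of Bonatti and Shinohara, who asked whether they can contain a non-degenerate continuum.
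\end{abstract}

\maketitle

\section{Introduction}

\subsection{General setting: Quasi-periodic motion and genericity}
Quasi-periodic motion is usually regarded as exceptional in the sense of Baire category. An open and dense set of circle diffeomorphisms have periodic orbits, and for the same reason an irrational rotation on a normally hyperbolic circle is destroyed by a small perturbation. Ruelle and Takens \cite{RT} based their objection to the quasi-periodic picture of turbulence on instability of this kind. Such arguments deal with one invariant circle at a time. They do not rule out that every perturbation which destroys some quasi-periodic circles leaves others.

The natural setting for this problem is Conley's decomposition of the dynamics into chain recurrence classes \cite{Co}. For a $C^1$-generic diffeomorphism, a class containing a periodic orbit is a homoclinic class \cite{BC}. The other classes are called \emph{aperiodic}; see \cite{Cr} for a survey. Bonatti and D\'\i az \cite{BD2} proved that they exist locally generically in dimension at least three. Their examples are adding machines. Bonatti and Shinohara \cite{BS2} then found aperiodic classes that are expansive, or not uniquely ergodic, or not minimal, or not transitive.

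All these examples are totally disconnected, because they are built by nesting unions of smaller and smaller boxes. In \cite[Section 1.3.3]{BS2} it is asked which topology an aperiodic class can have, and specifically whether it can contain a continuum that is not a point. Infinitely many attracting periodic circles are known to coexist locally generically \cite{BD2,To}, but those circles are normally hyperbolic, so generically they carry periodic orbits.

We show that an aperiodic class can itself be a continuum, and even a circle. Write $\TT=\RR/\ZZ$. For a sequence $\ell=(\ell_n)$ of positive integers, consider the compact connected group
\[
\SSS(\ell)=\{(\zeta_n)_{n\ge1}\in\TT^{\mathbb N}\mid \zeta_n=\ell_n\zeta_{n+1}\}.
\]
It is the circle if $\ell_n=1$ for all large $n$. Otherwise it is called a \emph{solenoid}.

\begin{theo}\label{t.main}
Let $M$ be a closed manifold of dimension at least three. There are an open set $\cO\subset\Diff^1(M)$, whose closure contains the identity, and a residual subset of $\cO$ in which every $f$ has
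\begin{enumerate}
\item uncountably many Lyapunov stable chain recurrence classes which are Jordan curves, and on which $f$ is conjugate to an irrational rotation;
\item for every solenoid $\SSS$, uncountably many Lyapunov stable chain recurrence classes on which $f$ is conjugate to a minimal translation of $\SSS$.
\end{enumerate}
\end{theo}

Each curve in (1) is invariant under $f$ itself, and not only under a power of $f$.

\subsection{Presentation of the main results}
The heart of the matter is in dimension three. Let $\DD\subset\mathbb C$ be the closed unit disc.

\begin{defi}
A \emph{periodic tube} of a diffeomorphism $f$ of a $3$-manifold is a $C^1$ embedding $\iota$ of $\TT\times\DD$ such that
\[
f(\iota(z,v))=\iota(z+p/q,v)
\]
for some fraction $p/q$ in lowest terms, called its \emph{angle}. We use the same name for the image of $\iota$, and regard $z$ as a function on this image.
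\end{defi}

\begin{theo}[Local form of Theorem \ref{t.main}]\label{t.local}
Let $M$ be a closed $3$-manifold. Every $f\in\Diff^1(M)$ with a periodic tube is in the closure of an open set in which generic diffeomorphisms satisfy (1) and (2) of Theorem \ref{t.main}.
\end{theo}

A periodic tube is destroyed by almost any perturbation. The main result of the paper is that it nevertheless reproduces itself, in the manner of the viral properties of \cite{Bo}.

\begin{theo}\label{t.viral}
Let $M$ be a closed $3$-manifold, let $V$ be a periodic tube of $f\in\Diff^1(M)$, and let $\varepsilon>0$. Arbitrarily close to $f$ there is $f_1$, equal to $f$ outside $V$, which has a neighborhood $\cU$ with the following property. Every $g\in\cU$ is a limit of diffeomorphisms that are equal to $g$ outside $V$ and have a periodic tube $\iota'$ inside $V$ with
\[
|z(\iota'(s,v))-s|\le\varepsilon\qquad\text{for all }(s,v)\in\TT\times\DD .
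\]
\end{theo}

Let us explain the strategy. To obtain adding machines, it is enough to create densely a periodic point with trivial derivative. This is a condition of finite codimension. Here we need a whole curve of periodic points, and the passage from $f_1$ to $g$ introduces an unknown error at every point of the curve.

A renormalization reduces the problem to a horseshoe whose points are replaced by circles. In it we find saddle circles carrying irrational rotations, joined by heteroclinic curves. These curves are transverse, hence robust, and they are folded with respect to one of the two strong foliations. By composing two folds of opposite kinds at matching heights, we make a stable and an unstable manifold coincide on an open set. Along such a \emph{flat connection} we can choose the relation between the past and future phases freely, except on one arc. Two flat connections with disjoint exceptional arcs cancel each other's folds, whatever these are. This yields a circle of periodic points, which we thicken into a tube.

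Several ingredients come from earlier work. The nested scheme follows \cite{BD2,BS2}, and the passage from rational to irrational rotations follows Anosov and Katok \cite{AK}. Spreading a prescribed map over many fundamental domains is a device used in \cite{BCVW,BS1}, and the renormalization is a $C^1$ variant of the one in \cite{BGH}. The relation between phases is a multivalued form of the scattering map of \cite{DLS}. We also use the covering argument of blenders \cite{BD1}, the mountain climbing argument \cite{Wh}, and the perturbations of derivatives of \cite{Fr,Ma}. The new ingredients are the flat connections and the cancellation of folds.

\subsection{Questions}
Our perturbations are small only in the $C^1$-topology, and our classes are one-dimensional. The following questions are not settled here.

\begin{ques}
Does Theorem \ref{t.main} hold in the $C^r$-topology for $r\ge2$?
\end{ques}

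\begin{ques}
Can a torus of dimension at least two, with a minimal translation, be a class of locally generic diffeomorphisms?
\end{ques}

\begin{ques}
Can the curves in Theorem \ref{t.main} be rectifiable, or have Diophantine rotation numbers?
\end{ques}

\subsection{Organization of the paper}
Section \ref{s.prel} collects standard tools. Section \ref{s.top} deduces Theorems \ref{t.main} and \ref{t.local} from Theorem \ref{t.viral}. Section \ref{s.model} constructs periodic tubes near a horseshoe of circles. Section \ref{s.ren} carries out the renormalization and proves Theorem \ref{t.viral}.

\section{Preliminaries}\label{s.prel}

Closeness of maps is meant in the $C^1$-topology unless stated otherwise. We write $|\cdot|$ also for the distance to $0$ in $\TT$.

\subsection{Attracting sets and genericity}
A compact set $V$ is \emph{attracting} if $f(V)\subset\operatorname{int}V$. This condition is open in $f$. A chain recurrence class that meets an attracting set is contained in it. An invariant compact set is \emph{Lyapunov stable} if it has a basis of forward invariant neighborhoods.

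In the Banach--Mazur game on a space $\cO$, two players alternately choose non-empty open sets $\cW_1\supset\cU_1\supset\cW_2\supset\cU_2\supset\cdots$. If the second player has a strategy which ensures $\bigcap\cU_n\subset\cG$, then $\cG$ is residual in $\cO$ \cite[Theorem 8.33]{Ke}.

\subsection{Perturbations along a circle}
Let $N=[-1,1]\times\TT^2$, with its flat metric.

\begin{lemm}\label{l.jet}
Let $Z$ be a $C^1$ circle embedded in the interior of $N$, let $U$ be a neighborhood of $Z$, and let $\varepsilon>0$.
\begin{enumerate}
\item Every embedding of $Z$ close enough to the inclusion extends to a diffeomorphism supported in $U$ and $\varepsilon$-close to the identity.
\item There is $\eta>0$, independent of $Z$ and $U$, with the following property. If a $C^1$ map $\Phi$ defined near $Z$ fixes $Z$ pointwise and $\|D\Phi-I\|<\eta$ on $Z$, then $\Phi$ coincides near $Z$ with a diffeomorphism supported in $U$ and $\varepsilon$-close to the identity.
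\item If $c$ parametrizes $Z$ and $(c',e_1,e_2)$ is a continuous frame along $c$, then $c$ extends to a $C^1$ embedding of a neighborhood of $\TT\times\{0\}$ in $\TT\times\RR^2$ whose derivative along $\TT\times\{0\}$ is this frame.
\end{enumerate}
\end{lemm}

\begin{proof}
For (1), extend the displacement by a $C^1$ retraction onto $Z$ and multiply it by a fixed bump function. For (2), take $\id+\chi\,(\Phi-\id)$, where $\chi$ equals $1$ near $Z$, is supported in the $r$-neighborhood of $Z$, and satisfies $|d\chi|\le2/r$. For small $r$ we have $|\Phi-\id|\le2\eta r$ on the support. Item (3) is Whitney's extension theorem.
\end{proof}

By (2) and (3), any small continuous change of the derivative along $Z$ that does not affect $TZ$ is realized by a small perturbation that does not affect $Z$.

\subsection{Maps of the circle}
We identify circle maps of degree one with their lifts. The rotation number of a homeomorphism depends continuously on it. A $C^\infty$ orientation preserving diffeomorphism with Diophantine rotation number is $C^\infty$-conjugate to a rotation \cite{He,Yo}.

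For a continuous map $\beta$ of degree one, put
\[
\drop(\beta)=\max_{t\le t'}\,(\beta(t)-\beta(t')).
\]
We call $\beta$ \emph{folded} if $0<\drop(\beta)<1$. This property is preserved by composition on either side with orientation preserving homeomorphisms. If the drop of a folded map is attained at $t_+<t_-$, then $\beta\le\beta(t_+)$ on $(-\infty,t_-]$ and $\beta\ge\beta(t_-)$ on $[t_+,\infty)$. Hence $t_-<t_++1$, the points $t_\pm$ are local extrema, and
\begin{equation}\label{e.marked}
\begin{aligned}
\beta(t_-)\le\beta&\le\beta(t_+)&&\text{on }[t_+,t_-],\\
\beta(t_-)\le\beta&\le\beta(t_+)+1&&\text{on }[t_-,t_++1].
\end{aligned}
\end{equation}
We call $t_\pm$ the \emph{marked points}. When $\beta$ is followed by a homeomorphism we keep the same marked points, and \eqref{e.marked} remains true.

\section{A topological principle for the genericity of circles and solenoids}\label{s.top}

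\subsection{A criterion for a class to be a circle or a solenoid}

\begin{prop}\label{p.limit}
Let $f$ be a homeomorphism of a compact metric space. Let $V_1\supset V_2\supset\cdots$ be non-empty attracting sets, and let $z_n:V_n\to\TT$ be continuous. Let $1\le\ell_n\le n$ be integers, let $p_n/q_n$ be fractions in lowest terms with $q_n>n!$, and let $0<\varepsilon_n<q_n^{-2}/10$ satisfy $\varepsilon_{n+1}\le\varepsilon_n/(2n)$. Assume that
\begin{itemize}
\item[(a)] $|z_n\circ f-z_n-p_n/q_n|\le\varepsilon_n$ on $V_n$;
\item[(b)] $|\ell_nz_{n+1}-z_n|\le\varepsilon_n$ on $V_{n+1}$;
\item[(c)] if $x,y\in V_n$ and $|z_n(x)-z_n(y)|\le4\varepsilon_n$, then $d(x,y)\le1/n$.
\end{itemize}
Then $\Lambda=\bigcap V_n$ is a Lyapunov stable chain recurrence class, and $f|_\Lambda$ is conjugate to a minimal translation of $\SSS(\ell)$.
\end{prop}

\begin{proof}
For $m\ge n$ we have $\ell_n\cdots\ell_{m-1}\varepsilon_m\le2^{n-m}\varepsilon_n$. By (b), the functions $\ell_n\cdots\ell_{m-1}z_m$ converge uniformly on $\Lambda$, as $m\to\infty$, to a function $\zeta_n$ with $|\zeta_n-z_n|\le2\varepsilon_n$ and $\zeta_n=\ell_n\zeta_{n+1}$. By (c), the map $\zeta=(\zeta_n):\Lambda\to\SSS(\ell)$ is injective. By (a), $\zeta_n\circ f-\zeta_n$ is a constant $\alpha_n$, and $|\alpha_n-p_n/q_n|\le5\varepsilon_n<q_n^{-2}$.

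Suppose that one of the $\alpha_n$ is rational. Then all are. If $\alpha_1$ has denominator $d$, the denominator of $\alpha_n$ is at most $d\,(n-1)!$, which is less than $q_n$ for $n\ge d$. This gives $|\alpha_n-p_n/q_n|>q_n^{-2}$, a contradiction.

So every $\alpha_n$ is irrational, and the translation by $(\alpha_n)$ is minimal on $\SSS(\ell)$. The set $\zeta(\Lambda)$ is compact and forward invariant, so it is all of $\SSS(\ell)$. Thus $\Lambda$ is a minimal set and lies in a single class. This class is contained in every $V_n$, so it equals $\Lambda$. The $V_n$ form a basis of forward invariant neighborhoods of $\Lambda$.
\end{proof}

The restriction $\ell_n\le n$ loses nothing, since inserting terms equal to $1$ in $\ell$ does not change the group $\SSS(\ell)$.

\subsection{Local genericity in dimension three}
We use four elementary operations on a periodic tube, written in its coordinates $(z,v)$.
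\begin{itemize}
\item Restricting $v$ to small discs gives any number of disjoint periodic tubes, as thin as we like.
\item A small perturbation $(z,v)\mapsto(z+p/q+\delta\chi(v),v)$, with $\chi$ a bump function, replaces the angle of a thinner tube by any nearby fraction.
\item A small radial contraction near $|v|=1/2$ makes $\{|v|\le1/2\}$ attracting, while $\{|v|\le1/4\}$ remains a periodic tube.
\item If $\ell$ is coprime to $q$, then $(s,v)\mapsto(\ell s,\frac12e^{2\pi iqs}+\delta v)$ is a periodic tube for small $\delta>0$. Its angle is $a/q$, where $\ell a\equiv p \pmod q$. We call it the \emph{$\ell$-cable}. On it, $z=\ell s$.
\end{itemize}

\begin{proof}[Proof of Theorem \ref{t.local}, assuming Theorem \ref{t.viral}]
Consider a solid torus $V$ with a coordinate $z$, a fraction $p/q$ and a number $\varepsilon$. Say that an open set $\cU$ is \emph{prepared} on $V$ if every $g\in\cU$ has the following properties:
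\begin{itemize}
\item $V$ is attracting, and $|z\circ g-z-p/q|\le\varepsilon$ on $V$;
\item $g$ is a limit of diffeomorphisms, equal to $g$ outside $V$, that have a periodic tube $\iota'$ in $V$ with $|z(\iota'(s,v))-s|\le\varepsilon$.
\end{itemize}
Given a periodic tube and an integer $n$, we can make the tube so thin, and then $\varepsilon$ so small, that (c) of Proposition \ref{p.limit} holds. We then apply the third operation, and apply Theorem \ref{t.viral} to the inner tube. This gives an arbitrarily small perturbation, supported in the tube, that has a prepared neighborhood. Finitely many disjoint tubes can be treated one after the other.

Starting from $f$, and after arranging $q>1$, this gives an open set $\cO$ arbitrarily close to $f$ that is prepared on one torus, called of level $1$. We describe a strategy for the second player in $\cO$.

Suppose that the current open set is prepared on finitely many disjoint tori of level $n$, and that the first player has chosen $\cW$ in it. We pick an element of $\cW$ that has a periodic tube as above in each torus of level $n$. In each of these tubes we take $2n$ disjoint thinner tubes, two for each $\ell\in\{1,\dots,n\}$. We change their angles slightly so that the denominators are primes larger than $(n+1)!$, and we pass to the corresponding $\ell$-cables. Finally we prepare the cables, with numbers $\varepsilon$ as small as Proposition \ref{p.limit} requires. All these perturbations can be made within $\cW$. The resulting solid tori are those of level $n+1$, and our move is an open subset of $\cW$ prepared on all of them.

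For a diffeomorphism in the intersection of the moves, every nested sequence of tori satisfies Proposition \ref{p.limit}. Each sequence $\ell$ with $\ell_n\le n$ arises from uncountably many nested sequences, and different nested sequences give disjoint classes. So (1) and (2) hold generically in $\cO$. The union of such sets $\cO$, taken closer and closer to $f$, is the required open set.
\end{proof}

\subsection{Higher dimensions}

\begin{proof}[Proof of Theorem \ref{t.main}]
In dimension three the identity is a limit of diffeomorphisms with periodic tubes, so Theorem \ref{t.local} applies.

Let $d=\dim M\ge4$, and embed $S^3\times\RR^{d-3}$ in a ball of $M$. Take $f$ close to the identity and equal to $(x,y)\mapsto(h(x),\lambda y)$ near $S^3\times\{0\}$, with $0<\lambda<1$. Here $h$ belongs to the open set found for $S^3$, and is so close to the identity that the sphere is normally contracting. By the persistence of such manifolds \cite{HPS}, every $g$ near $f$ has an attractor which is a $C^1$ graph over $S^3$ depending continuously on $g$. Let $h_g\in\Diff^1(S^3)$ be the induced map.

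The map $g\mapsto h_g$ is continuous. It is also open, because a diffeomorphism of the graph close to the identity extends to a diffeomorphism of $M$ close to the identity. Hence it pulls residual sets back to residual sets. Finally, an attractor of the restriction of $g$ to the graph is an attractor of $g$ \cite{Co}. The minimal sets constructed above are decreasing intersections of attractors, so they are Lyapunov stable classes of $g$.
\end{proof}

\section{Periodic tubes near a horseshoe of circles}\label{s.model}

Write $N=\Sigma\times\TT$, where $\Sigma=[-1,1]\times\TT$ has coordinates $(u,\xi)$ and the last factor has coordinate $\theta$. The universal cover of $N$ is $E=[-1,1]\times\RR^2$, with $\ZZ^2$ acting on $(\xi,\theta)$. Fix a square $Q\subset\{|u|<1/2,\ 0<\xi<1\}$. We call $Q\times\TT$ the \emph{box}. Its lifts to $E$ are called \emph{cells}, and are numbered by the integer part of $\xi$. The diffeomorphisms of $N$ that we consider are the identity near the boundary.

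\begin{prop}\label{p.key}
There is a smooth isotopy of $N$, supported in $\{|u|<1/2\}$, from the identity to a diffeomorphism $F_0$ which has a neighborhood $\cV$ with the following property. For every $F\in\cV$ there are diffeomorphisms $\Phi$, arbitrarily close to the identity and supported in $\{|u|<3/4\}$, such that $F'=F\circ\Phi$ has a power $F'^k$ with a periodic tube $U$, and:
\begin{itemize}
\item[(P1)] The tubes $F'^i(U)$, $0\le i<k$, are disjoint and lie in the box. The coordinate $\theta$ has degree one on each of them.
\item[(P2)] Let $\hat F'$ be the lift of $F'$ close to the endpoint $\hat F_0$ of the lifted isotopy. For exactly one $i$, it sends the lifts of $F'^i(U)$ to the next cell. For all other $i$, it keeps them in their cells.
\item[(P3)] The lifted coordinate $\theta$ varies by at most $k$ on the image of $[0,1]\times\DD$ in $U$.
\end{itemize}
\end{prop}

The proof occupies this section. It consists of finitely many perturbations, each as small as we wish, and we keep the name $F$ for the perturbed map.

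\subsection{The model}\label{ss.model}
Take affine coordinates $(x,y)\in[-1,1]^2$ on $Q$. Let $h$ be a smooth circle diffeomorphism with $h(\theta)=4\theta$ on $[-0.1,0.1]$ and $h'<1/2$ on $J=[0.3,0.7]$. It maps $[0.1,0.9]$ into the interior of $J$.

We use the following symbols. The \emph{regular} symbols are $(\pm,j)$ for $j\in\ZZ/100\ZZ$, the two symbols $(\pm,*)$, and a \emph{winding} symbol $\mathsf W$. There are two further symbols, $\mathsf F$ and $\mathsf B$. To each symbol $i$ we attach numbers $x_i,y_i\in(-1,1)$. We choose them, and $\kappa>0$, so that the slabs $|x-x_i|\le\kappa$ are disjoint and contained in $|x|<1$, and likewise for $y$. Let $a$ be large.

For a regular symbol $i$, the \emph{branch} $i$ of $F_0$ is
\[
(x,y,\theta)\mapsto\big(a(x-x_i),\ y_i+b_iy,\ h_i(\theta)\big),\qquad|x-x_i|\le1/a .
\]
Here $h_{(\pm,j)}(\theta)=h(\theta+j/100)$, and $h_i=h$ for the other regular symbols. We take $b_i=2/a$ for the symbols with sign $+$, and $b_i=1/(2a)$ for the others.

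Let $T$ be a diffeomorphism of $\RR\times\TT$, isotopic to the identity with support in $(-\kappa,\kappa)\times\TT$, such that the $\theta$-component of $T(0,\cdot)$ has drop $1/4$. The branch $\mathsf F$ is
\[
(x,y,\theta)\mapsto\big(a(x-x_{\mathsf F}),\ (y_{\mathsf F},0)+T(y/a,\theta)\big),\qquad|x-x_{\mathsf F}|\le1/a .
\]
The inverse of the branch $\mathsf B$ has the same form, with the roles of $x$ and $y$ exchanged.

These branches extend to a diffeomorphism $F_0$ as follows. In $\Sigma$, shrink the rectangles $|x-x_i|\le1/a$ to small discs, move the discs one at a time, and expand them to their images. Let the disc of $\mathsf W$ go once around the annulus, and the others zero times. Then compose with isotopies supported near the slabs, which produce the maps $h_i$ and $T$. In this way the lift of the branch $\mathsf W$ goes to the next cell, and the other branches stay in their cells.

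For large $a$, the regular branches define a normally hyperbolic lamination by circles over a full shift. We define itineraries by means of small disjoint neighborhoods of the domains of the branches. By the persistence of normally hyperbolic laminations \cite[Sections 6--7]{HPS}, the following holds for $F$ in a small neighborhood $\cV$ of $F_0$.
\begin{itemize}
\item The points with a given regular itinerary $\omega$ form a $C^1$ graph over $\theta$, called the \emph{leaf} $C_\omega$. In the coordinate $\theta$, the restriction of $F$ to $C_\omega$ is close to $h_{\omega_0}$.
\item The points of the box with a given regular past form a $C^1$ \emph{unstable annulus}, close to an annulus $\{y=\mathrm{const}\}$. It is foliated by strong unstable curves, which are close to $x$-lines. Symmetrically, each regular future gives a \emph{stable annulus}.
\item The leaves, annuli and strong curves depend continuously on $(F,\omega)$ in the $C^1$-topology.
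\end{itemize}
We shrink $\cV$ finitely many times below, in a way that depends only on the model.

\subsection{Saddle circles with irrational rotations}

\begin{lemm}\label{l.saddle}
After an arbitrarily small perturbation, any $F\in\cV$ has two periodic leaves $\Gamma_\pm$, whose words $w_\pm$ use only symbols of sign $\pm$, with the following property. In suitable $C^1$ coordinates near $\Gamma_\pm$, the return map is
\[
L_\pm(x,y,\theta)=(a_\pm x,\ b_\pm y,\ \theta+\rho_\pm),
\]
where $0<b_\pm<1<a_\pm$, the numbers $\rho_\pm$ are irrational, and $a_-b_-<1<a_+b_+$.
\end{lemm}

\begin{proof}
The two signs are treated in the same way and with disjoint supports, so we omit the sign. Fix $\varepsilon>0$.

{\bf Step 1: Moving a rotation number.}
Consider a leaf whose last past symbol is $*$, written as a graph $(x,y)=\gamma(\theta)$. The map
\[
(v,\theta)\mapsto(v+\gamma(\theta+t)-\gamma(\theta),\ \theta+t)
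\]
slides it along itself. The leaves form a $C^1$-compact family. Hence there is $t_0>0$ such that, for all these leaves and all $|t|\le t_0$, this map can be cut off to a diffeomorphism $\Phi_t$ that is $\varepsilon$-close to the identity and supported in the slab $|y-y_*|<\kappa$. We look for a periodic leaf whose rotation number for $\Phi_t\circ F$ depends on $t$.

Call \emph{$u$-curve} a graph over $x\in[-1,1]$ in the box with slope at most $10^{-3}$. The image of a $u$-curve under any regular branch contains a $u$-curve. On a $u$-curve $\theta$ varies by at most $0.002$, so there is $j$ such that $\theta+j/100$ stays within $0.01$ of an integer. We say that $j$ \emph{centers} the curve.

The fixed leaf of the symbol $0$ contains a fixed point with $\theta\in J$. Its strong unstable curve is a $u$-curve. Let $S_0$ be the $u$-curve in the image of this curve under the branch $*$. Inductively, let $j_i$ center $S_{i-1}$, and let $S_i$ be the $u$-curve in the image of $S_{i-1}$ under the branch $j_i$. Put $v=j_1\cdots j_r$.

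The leaf with past $0^\infty*$ and future $v0^\infty$ meets $S_0$ at a point, with coordinate $\theta_0$, whose $i$-th iterate is on $S_i$ for $i\le r$. At each of these steps, the leaf map has derivative at least $3$ on the arc of radius $0.09$ around the orbit. Let $G$ be the lift of the map induced by $F^r$ on the leaf. For large $r$, it follows that there is an integer $m$ with
\[
G(\theta_0-t_0/2)\le m-0.35,\qquad G(\theta_0+t_0/2)\ge m+0.35 .
\]

Now consider the periodic leaf with word $w=0^n*v$. It visits the support of $\Phi_t$ once per period. Let $H_t$ be the lifted return map of $\Phi_t\circ F$ on this leaf, taken at the beginning of the block $0^n$. As $n\to\infty$, the image of $J$ after the symbols $0^n*$ shrinks to $\theta_0$, and the map induced along $v$ converges to $G$. So for large $n$,
\[
H_{t_0}(0.3)\ge0.3+m,\qquad H_{-t_0}(0.7)\le0.7+m-1 .
\]
The rotation numbers of $H_{t_0}$ and $H_{-t_0}$ are therefore different.

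{\bf Step 2: Linearization.}
The map $H_t$ is conjugate to $H+t$, where $H$ is the return map of $F$ on the leaf that follows $*$. Replace $H$ by a nearby $C^\infty$ map, using Lemma \ref{l.jet}(1). The two extreme rotation numbers remain different, so some $t$ gives a Diophantine rotation number $\rho$. After this perturbation, the return map on the leaf $\Gamma$ is the rotation by $\rho$ in a $C^1$ coordinate.

The strong directions along $\Gamma$ are spanned by continuous vector fields, on which the return map acts by positive continuous multipliers. Approximate the logarithms of the multipliers by trigonometric polynomials. Each of these is a constant plus a coboundary over the rotation. So an arbitrarily small change of the derivative along $\Gamma$ makes it constant and diagonal in a continuous frame. Lemma \ref{l.jet}(3) and (2) then give the linear form.

The logarithm of the product of the two constants is close to the mean logarithm of the normal determinant of the return map. At each step this determinant is close to $2$ for the sign $+$, and close to $1/2$ for the sign $-$.
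\end{proof}

From now on, $(x,y,\theta)$ denote these linear coordinates, with $\theta$ oriented as in the box. The letters $\Gamma,\Gamma',\Gamma''$ denote elements of $\{\Gamma_-,\Gamma_+\}$, not necessarily distinct.

\subsection{Connections}
Let $W^u(\Gamma)$ and $W^s(\Gamma)$ be the invariant manifolds of $\Gamma$ for its return map. The function $\theta$ on $\{y=0\}$ extends by the dynamics to a $C^1$ submersion $\theta^-:W^u(\Gamma)\to\TT$, the \emph{past phase}. Its fibers are the strong unstable curves. The \emph{future phase} $\theta^+:W^s(\Gamma)\to\TT$ is defined in the same way.

\begin{defi}
Let $\cR\subset\TT^2$ be compact. A \emph{connection} from $\Gamma$ to $\Gamma'$ \emph{realizing} $\cR$ consists of a $C^1$ map $s$ from a neighborhood of $\cR$ to $N$ and an integer $m$, such that:
\begin{itemize}
\item $s(\cR)\subset W^u(\Gamma)$ and $F^m(s(\cR))\subset W^s(\Gamma')$;
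\item the map $(\theta^-\circ s,\ \theta^+\circ F^m\circ s)$ coincides on $\cR$ with a translation of $\TT^2$;
\item all points of $s(\cR)$ have the same itinerary, and it is not periodic.
\end{itemize}
The connection is \emph{forward} if the two invariant manifolds are transverse along it and $\cR=\{(\theta,\beta(\theta))\}$ for a $C^1$ map $\beta$ of degree one. It is \emph{backward} if they are transverse and $\cR=\{(\alpha(\theta),\theta)\}$ for such a map $\alpha$. It is \emph{regular} if it is forward and $\beta$ is a diffeomorphism.
\end{defi}

A connection that realizes $\cR$ also realizes its translates and compact subsets, after translating the argument of $s$. The map $s$ sends embedded $C^1$ curves in $\cR$ to embedded $C^1$ curves, because the phases provide a left inverse.

By iterating, we may assume that the \emph{departure set} $s(\cR)$ lies in the plane $\{y=0\}$ of the chart of $\Gamma$, and that the \emph{arrival set} $F^m(s(\cR))$ lies in the plane $\{x=0\}$ of the chart of $\Gamma'$.

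Itineraries control the supports of our perturbations. A small neighborhood of an arrival or departure set is disjoint from all other iterates of that set, and from the orbits of $\Gamma_\pm$. It is also disjoint from the orbits of any finitely many other connections, provided their itineraries are not shifts of the given one. A perturbation supported there leaves those connections unchanged, and preserves the linear charts after they are shrunk. We always combine connections whose itineraries are distinct in this sense.

\begin{lemm}\label{l.supply}
For any $\Gamma,\Gamma'$ and $\varepsilon>0$, there are connections from $\Gamma$ to $\Gamma'$ of each of the following kinds, with infinitely many distinct itineraries:
\begin{enumerate}
\item forward with $\beta$ folded, and backward with $\alpha$ folded;
\item regular, with a diffeomorphism $\nu$ that maps the complement of an arc of length less than $\varepsilon$ into an arc of length less than $\varepsilon$.
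\end{enumerate}
Those in (1) do not use the symbol $\mathsf W$. Those in (2) use it once or not at all, as we choose.
\end{lemm}

\begin{proof}
Let $w,w'$ be the words of $\Gamma,\Gamma'$.

(1) Consider an itinerary $w^\infty v\,\mathsf F\,w'^\infty$, where $v$ is any regular word without $\mathsf W$. For $F_0$, the image of an unstable annulus under the branch $\mathsf F$ meets each stable annulus transversally along a circle. The preimage of this circle is transverse to the strong unstable curves. The projection of the circle along the strong stable curves has drop close to $1/4$. By compactness, these facts persist in $\cV$, uniformly in the itineraries. So the past phase parametrizes the circle, and the future phase is a folded function of it. The symbol $\mathsf B$ gives the backward connections.

(2) Consider the leaf with itinerary $w^\infty v\,0^nw'^\infty$, where $0=(+,0)$ and $v$ is empty or equal to $\mathsf W$. It is a regular connection. Along the block $0^n$, the leaf maps expand on $[-0.1,0.1]$, send the complement of this arc into $J$, and contract on $J$. Their composition sends the complement of an exponentially small arc into an exponentially small arc. The diffeomorphism $\nu$ is obtained from this composition by composing on both sides with strong holonomies and fixed changes of coordinates. These homeomorphisms stay in a compact family as $n\to\infty$, which gives (2).
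\end{proof}

\begin{lemm}\label{l.oper}
The following operations, and their time reversals, can be performed.
\begin{enumerate}
\item In a forward connection, $\beta$ can be replaced by any nearby map $\tilde\beta$, by a perturbation whose size tends to zero as $\tilde\beta\to\beta$.
\item Suppose that $\cR$ is realized from $\Gamma$ to $\Gamma'$, and that $\nu$ is the diffeomorphism of a regular connection from $\Gamma'$ to $\Gamma''$. For any $t\in\TT$, after an arbitrarily small perturbation, the set
\[
\{(\theta,\nu(\theta'+t))\mid(\theta,\theta')\in\cR\}
\]
is realized from $\Gamma$ to $\Gamma''$. If the first connection is forward, so is the new one.
\item Suppose that there are a forward connection from $\Gamma$ to $\Gamma'$ with map $\beta$, and a backward connection from $\Gamma'$ to $\Gamma''$ with map $\alpha$. After an arbitrarily small perturbation, the set
\[
\{(\theta,\theta'')\mid\beta(\theta)=\alpha(\theta'')\}
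\]
is realized from $\Gamma$ to $\Gamma''$.
\end{enumerate}
In (2) and (3), the new itinerary is the concatenation of the two given ones, with a long repetition of the word of $\Gamma'$ between them.
\end{lemm}

\begin{proof}
We work in the chart of $\Gamma'$, where the return map is $L(x,y,\theta)=(ax,by,\theta+\rho)$.

(1) Up to a constant in the last coordinate, the arrival curve is $(0,Y(\theta),\beta(\theta))$. Move it to $(0,Y(\theta),\tilde\beta(\theta))$ by Lemma \ref{l.jet}(1). Transversality is an open condition.

(2) Near the departure curve of the regular connection, the preimage of $W^s(\Gamma'')$ is a graph $x=X(y,\theta)$. On it the future phase is a $C^1$ function $\phi(y,\theta)$, and $\phi(0,\cdot)=\nu$ up to translations, which we absorb in $t$ and in the definition of a connection. The preimage of this graph under $L^n$ is the graph of $a^{-n}X(b^ny,\theta+n\rho)$, with phase $\phi(b^ny,\theta+n\rho)$.

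Let $n\to\infty$ with $n\rho\to t$. These two functions converge in $C^1$ to $0$ and to $\nu(\theta+t)$. So there are maps
\[
\Phi_n(x,y,\theta)=(x+X_n(y,\theta),\ y,\ \theta_n(y,\theta)),
\]
converging to the identity, that send $(0,y,\theta)$ to a point of this graph with phase $\nu(\theta+t)$. Cut $\Phi_n$ off outside a small fixed neighborhood of the arrival set of the first connection, and replace $F$ by $\Phi_n\circ F$. For large $n$, the new orbits follow the forward orbit of the arrival set and then the regular connection. They do not return to the support, so they give the required connection. Transversality is preserved because the graphs converge to $\{x=0\}$.

(3) Near the arrival curve of the forward connection, the image of $W^u(\Gamma)$ is parametrized by the past phase $\theta$ and by $x$, as $(x,Y(\theta,x),\beta(\theta,x))$. After $j$ further iterates of $L$ it becomes
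\[
\sigma(\theta,x)=\big(x,\ b^jY(\theta,a^{-j}x),\ \beta(\theta,a^{-j}x)+j\rho\big).
\]
Put $\sigma^0(\theta,x)=\sigma(\theta,0)+(x,0,0)$. Extend the parameter $\theta$ from this surface to a $C^1$ function $\vartheta$ near the curve $\sigma(\cdot,0)$, and let
\[
\Phi=\id+(\sigma^0-\sigma)(\vartheta,x).
\]
This map sends $\sigma$ to $\sigma^0$ and fixes the curve. Along the curve,
\[
D\Phi-I=(\partial_x\sigma^0-\partial_x\sigma)\,dx=O(a^{-j}).
\]
By Lemma \ref{l.jet}(2), it is realized by a perturbation that is small when $j$ is large. We do the same, in reverse time, for the backward connection.

After these perturbations there are $C^1$ functions $X,Y$, constants $c,c'$, and $\delta>0$ with the following properties. For $|x|\le\delta$, the point $(x,Y(\theta),\beta(\theta)+c)$ comes from $\Gamma$ with past phase $\theta$. For $|y|\le\delta$, the point $(X(\theta''),y,\alpha(\theta'')+c')$ goes to $\Gamma''$ with future phase $\theta''$.

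Choose $n$ large with $c+n\rho$ close to $c'$. A small translation in the last coordinate near the arrival curve changes $c$ so that $c+n\rho=c'$; we decrease $\delta$ once, independently of $n$. The map $L^n$ sends
\[
\big(a^{-n}X(\theta''),\ Y(\theta),\ \beta(\theta)+c\big)
\quad\text{to}\quad
\big(X(\theta''),\ b^nY(\theta),\ \beta(\theta)+c'\big).
\]
The first point is a $C^1$ function of $(\theta,\theta'')\in\TT^2$ and has past phase $\theta$. When $\beta(\theta)=\alpha(\theta'')$, the second point has future phase $\theta''$. As before, the intermediate iterates avoid the supports. This is the required connection.
\end{proof}

\subsection{Flat connections}
Let $I=[t_0,t_1]$ and $I'=[t_0',t_1']$ be intervals of length less than $1$. A \emph{bridge} for $I\times I'$ is an embedded $C^1$ arc from $(t_1,t_1')$ to $(t_0+1,t_0'+1)$ such that:
\begin{itemize}
\item apart from its endpoints, it lies in $(t_1,t_0+1)\times(t_1',t_0'+1)$;
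\item at both endpoints, both components of its tangent vector are positive.
\end{itemize}
We identify these sets with their images in $\TT^2$. A connection is \emph{flat} if it realizes the union of a rectangle $I\times I'$ and a bridge, where $I$ and $I'$ have length greater than $1/2$. Over the interior of the rectangle, the two invariant surfaces coincide.

\begin{prop}\label{p.flat}
For any $\Gamma,\Gamma'$, an arbitrarily small perturbation creates a flat connection from $\Gamma$ to $\Gamma'$. Its itinerary contains $\mathsf W$ once or not at all, as we choose. Finitely many given connections can be kept unchanged.
\end{prop}

\begin{proof}
Take a forward connection from $\Gamma$ to $\Gamma$ and a backward connection from $\Gamma$ to $\Gamma'$, with folded maps $\beta$ and $\alpha$. Let $t_\pm$ and $t_\pm'$ be their marked points.

{\bf Step 1: Matching the heights.}
The arc $K=[\beta(t_-),\beta(t_+)]$ has length in $(0,1)$. Take $\nu$ as in Lemma \ref{l.supply}(2), with $\varepsilon$ small. As $t$ varies, the length of $\nu(K+t)$ takes a value below $\varepsilon$ and a value above $1-\varepsilon$. So for some $t$ it equals $\alpha(t_+')-\alpha(t_-')$. By Lemma \ref{l.oper}(2) and a translation, we may assume
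\[
\beta(t_+)=\alpha(t_+'),\qquad\beta(t_-)=\alpha(t_-').
\]
Both maps still satisfy \eqref{e.marked}.

{\bf Step 2: Flattening.}
The derivatives vanish at the marked points. Hence arbitrarily small $C^1$ changes, allowed by Lemma \ref{l.oper}(1), give the following properties for some $\delta>0$.
\begin{itemize}
\item Both maps are smooth, and $\beta(t_\pm+t)=\alpha(t_\pm'+t)$ for $|t|\le2\delta$. These two functions of $t$ are constant for $|t|\le\delta$, and have non-zero derivative for $\delta<|t|\le2\delta$.
\item The inequalities \eqref{e.marked} are strict on the open intervals between these plateaus.
\item On corresponding open intervals, $\beta$ and $\alpha$ have no common critical value.
\end{itemize}
Indeed, small bumps first make the marked extrema strict, at common heights. We then make both maps constant near the marked points, and add the same small profile to both. Finally we smooth the maps away from these neighborhoods and put their critical values in general position.

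{\bf Step 3: Climbing.}
Consider the set $\{\beta(\theta)=\alpha(\theta'')\}$. It contains the two squares $[t_\pm-\delta,t_\pm+\delta]\times[t_\pm'-\delta,t_\pm'+\delta]$. Look at its intersection with the rectangle
\[
[t_++\delta,\ t_--\delta]\times[t_+'+\delta,\ t_-'-\delta].
\]
By the strict inequalities, it meets the boundary only at the lower left and upper right corners. Near these corners it is a segment of slope one. In the interior it is a smooth curve, because there is no common critical value. It is thus a compact one-dimensional manifold with exactly two boundary points, so it contains an arc joining them.

The same argument applies between the square at $t_-$ and the square at $t_++1$. These two arcs and the diagonal of the square at $t_-$ form a bridge for the square at $t_+$. By Lemma \ref{l.oper}(3), this square and its bridge are realized from $\Gamma$ to $\Gamma'$.

{\bf Step 4: Enlarging the square.}
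Take regular connections from $\Gamma$ to itself and from $\Gamma'$ to itself as in Lemma \ref{l.supply}(2), with $\varepsilon<\min(2\delta,1/2)$. One of them may contain $\mathsf W$. The inverses of their diffeomorphisms have the same north--south property. Compose with them on both sides by Lemma \ref{l.oper}(2), choosing the translations so that the sides of the square cover the exceptional arcs. The square becomes a rectangle with sides longer than $1/2$, and the bridge remains a bridge.
\end{proof}

\subsection{A circle of periodic points}

\begin{prop}\label{p.circle}
After an arbitrarily small perturbation there is an embedded $C^1$ circle $C$ in the box, of degree one in $\theta$, with the following properties.
\begin{enumerate}
\item The map $F^k$ fixes $C$ pointwise for some $k$. The points of $C$ have a common itinerary, which contains $\mathsf W$ exactly once in every $k$ consecutive symbols.
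\item At some point of $C$, the map induced by $DF^k$ on the normal bundle has trace $0$ and determinant $1$.
\item The lift of the box coordinate $\theta$ varies by at most $k-1$ along one turn of $C$.
\end{enumerate}
\end{prop}

\begin{proof}
Create a flat connection from $\Gamma_-$ to $\Gamma_+$ that uses $\mathsf W$ once, and one from $\Gamma_+$ to $\Gamma_-$ that does not use it. Regard both realized sets as subsets of the torus with coordinates $(\theta_-,\theta_+)$, the phases on $\Gamma_-$ and $\Gamma_+$. For the second set this means exchanging the two coordinates.

{\bf Step 1: Cancelling the folds.}
Each bridge lies in a product of two closed arcs of length less than $1/2$, the complements of the sides of its rectangle. Translate the second set so that, in each coordinate, its arc is disjoint from that of the first set. Each bridge then lies in the interior of the other rectangle.

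Join the two bridges by two arcs on which both coordinates increase with positive derivative. These arcs lie in both rectangles. We obtain an embedded closed $C^1$ curve
\[
z\mapsto(\theta_-(z),\theta_+(z)),\qquad z\in\TT,
\]
of class $(1,1)$, which is realized by both connections.

{\bf Step 2: Closing.}
In the chart of $\Gamma_\pm$, the arrival and departure curves are
\[
\big(0,\ Y_\pm(z),\ \theta_\pm(z)+c_\pm\big)
\quad\text{and}\quad
\big(X_\pm(z),\ 0,\ \theta_\pm(z)+c_\pm'\big).
\]
All four curves are embedded. Let $n_\pm$ be large, with $c_\pm+n_\pm\rho_\pm$ within a small tolerance of $c'_\pm$. Omitting the sign, $L^n$ sends the curve
\[
\big(a^{-n}X(z),\ Y(z),\ \theta(z)+c\big)
\quad\text{to}\quad
\big(X(z),\ b^nY(z),\ \theta(z)+c+n\rho\big).
\]
The first curve is $C^1$-close to the arrival curve, and the second is $C^1$-close to the departure curve. By Lemma \ref{l.jet}(1), four small perturbations with fixed disjoint supports join these pieces, preserving the parameter $z$. The intermediate iterates avoid the supports.

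This gives a circle $C$, which we take at the departure from $\Gamma_-$, satisfying (1). Its shape converges to a fixed curve while $k\to\infty$, so (3) holds too.

For a given tolerance, the admissible integers $n_\pm$ form sets with bounded gaps. Since $a_-b_-<1<a_+b_+$, we can let $n_\pm\to\infty$ while
\begin{equation}\label{e.det}
(a_-b_-)^{n_-}(a_+b_+)^{n_+}
\end{equation}
stays in a compact subset of $(0,\infty)$.

{\bf Step 3: An elliptic point.}
Take $z_0$ in the interior of one of the two joining arcs. Then $\theta_\pm'(z_0)\neq0$, so in both charts we can identify the normal space at $z_0$ with the $(x,y)$-plane.

Let $A_1,A_2$ be the normal maps of the two connections at $z_0$, before the closing. The point $z_0$ is in the interior of both rectangles, so each connection sends the plane $\{y=0\}$ to the plane $\{x=0\}$ there. Hence the upper left entries of $A_1$ and $A_2$ vanish, and their lower left entries do not.

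The normal derivative of the return map at $z_0$ is conjugate to
\[
A=\tilde A_2\,\diag(a_+,b_+)^{n_+}\,\tilde A_1\,\diag(a_-,b_-)^{n_-},
\]
where $\tilde A_i$ is as close to $A_i$ as we wish if the tolerance is small and the $n_\pm$ are large. Let $R_\phi$ be the rotation of angle $\phi$, and fix a small $\phi_0>0$ before choosing the tolerance. By Lemma \ref{l.jet}, without moving the circles, we may replace $\tilde A_1$ by $R_{\phi_0}\tilde A_1$ and $\tilde A_2$ by $R_\phi\tilde A_2$, for any $|\phi|\le\phi_0$. Then $\operatorname{tr}A/(a_+^{n_+}a_-^{n_-})$ is uniformly close to a fixed non-zero multiple of $\sin\phi$. So some $\phi$ gives trace zero.

The determinant of $A$ is positive, and by \eqref{e.det} it stays bounded away from $0$ and $\infty$. Multiply each of the $k$ normal derivatives along the orbit of $z_0$ by $(\det A)^{-1/(2k)}$. This factor tends to $1$, so by Lemma \ref{l.jet}(2) the perturbation is small. It gives (2).
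\end{proof}

\subsection{From a circle of periodic points to a tube}
The normal derivative may still be hyperbolic along most of $C$. We remove this by letting the points of $C$ drift, with a long pause near the elliptic point.

\begin{lemm}\label{l.tube}
Let $G$ be a diffeomorphism of $N$ that fixes an embedded $C^1$ circle $C\subset\operatorname{int}N$ pointwise. Suppose that at one point of $C$ the normal derivative has trace $0$ and determinant $1$. Then an arbitrarily small perturbation, supported in any given neighborhood of $C$, has a periodic tube with core $C$.
\end{lemm}

\begin{proof}
Parametrize $C$ by $t\in\TT$, with the given point at $t=0$. In a continuous frame whose first vector is $\partial_t$, the derivative is a loop $A(t)$ in the group
\[
\mathbb G=\left\{\begin{pmatrix}1&c\\0&P\end{pmatrix}\ \middle|\ c\in\RR^2,\ P\in GL^+(2,\RR)\right\}.
\]
We choose the frame so that $A(0)=A_0:=\diag(1,R_{\pi/2})$.

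This loop is null-homotopic. Indeed, embed $N$ in $\RR^3$ as a thickened torus. Then $G$ extends by the identity to an orientation preserving diffeomorphism of $\RR^3$. It preserves linking numbers, and hence the homotopy class of every normal vector field along $C$.

After a small change of the loop, we may assume $A=A_0$ on $[-2\eta,2\eta]$ for some $\eta>0$. Let $X\ge0$ be a smooth $C^1$-small vector field on $\TT$ that vanishes exactly on $I=[-\eta,\eta]$. There are arbitrarily small $\delta>0$ for which the flow of $X+\delta$ has an integer period $n$. Let $\phi$ be its time-one map. It is close to the identity, it is conjugate to the rotation by $1/n$, and it equals $t+\delta$ on $[-\eta,\eta-\delta]$. Put
\[
B(t)=A(t)\,\diag(\phi'(t),1,1),\qquad W(t)=B(\phi^{n-1}t)\cdots B(t)\in\mathbb G .
\]
If $t$ and $t+\delta$ are in $I$, then $W(t+\delta)=A_0W(t)A_0^{-1}$. We modify $B$ over $I$ so that the full products become the identity.

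{\bf Step 1: A uniform homotopy.}
The number of points of an orbit outside $[-2\eta,2\eta]$ is bounded independently of $\delta$. So for $t\in I$,
\[
W(t)=\diag(\lambda_2,R_{\pi/2}^{j_2})\ \Pi\ \diag(\lambda_1,R_{\pi/2}^{j_1}),
\]
where $\Pi$ is a product of boundedly many factors $B$, and $n-j_1-j_2$ is bounded. Moreover $\lambda_2\le1$, because $X+\delta$ is smallest on $I$. The upper left entry of $W(t)$ is $1$, so $W(t)$ stays in a compact subset of $\mathbb G$ independent of $\delta$.

Since $A$ is null-homotopic, it lifts to a loop in the universal cover $\tilde{\mathbb G}$, and this gives a lift of $W$. The fourth power of the lift of $A_0$ is central. Dividing the lift of $W$ by the $\lfloor n/4\rfloor$-th power of this central element, we get a continuous lift $\tilde W:I\to\tilde{\mathbb G}$. It takes values in a compact set independent of $\delta$, and satisfies the same conjugacy relation as $W$.

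Write $P=R_\psi e^S$ with $\psi\in\RR$ and $S$ symmetric. Then $(c,\psi,S)$ are global coordinates on $\tilde{\mathbb G}$, and conjugation by $A_0$ is linear in them. Multiply the coordinates of $\tilde W(t)^{-1}$ by $\tau\in[0,1]$ and project to $\mathbb G$. We obtain matrices $V_\tau(t)$ with
\[
V_0=I,\qquad V_1=W^{-1},\qquad V_\tau(t+\delta)=A_0V_\tau(t)A_0^{-1}.
\]
They and their inverses are bounded and Lipschitz in $\tau$, uniformly in $t$ and $\delta$.

{\bf Step 2: The correction.}
Let $\tau:I\to[0,1]$ be a fixed Lipschitz function, equal to $0$ near $-\eta$ and to $1$ near $\eta$. For $t\in[-\eta,\eta-\delta]$, replace $B(t)=A_0$ by
\[
B'(t)=V_{\tau(t+\delta)}(t+\delta)\,A_0\,V_{\tau(t)}(t)^{-1}
=A_0\,V_{\tau(t+\delta)}(t)\,V_{\tau(t)}(t)^{-1}.
\]
Elsewhere put $B'=B$. Then $B'$ is continuous, has the same first column as $B$, and satisfies $B'-B=O(\delta)$.

For $t\in[-\eta,-\eta+\delta]$, the product of $B'$ across $I$ telescopes to $A_0^jW(t)^{-1}$, where $j$ is the number of factors. So the product over the whole period is $W(t)W(t)^{-1}=I$. Every orbit meets this interval, so the same holds for all $t$.

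{\bf Step 3: Realization.}
The cocycle $B'$ over $\phi$ now has a continuous invariant frame whose first vector is $n(X+\delta)\partial_t$: choose it on a fundamental interval, with matching ends, and extend it by $B'$. By Lemma \ref{l.jet}(3), this frame is the derivative of an embedding $\iota$ whose core conjugates the rotation by $1/n$ to $\phi$. The map
\[
\iota(s,v)\mapsto\iota(s+1/n,v)
\]
induces $\phi$ on $C$ and has derivative $B'$ along $C$. These are as close as we wish to the identity and to $DG$. By Lemma \ref{l.jet}(1) and then (2), a small perturbation of $G$ coincides with this map near $C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.key}]
Apply Lemma \ref{l.saddle} and Proposition \ref{p.circle}. The $k$ iterates of $C$ are disjoint, since $\mathsf W$ occurs once per period. So the perturbation of $G=F^k$ given by Lemma \ref{l.tube} is realized by a small perturbation of $F$ near $C$. A thin enough tube satisfies (P1), (P2) and (P3). All the perturbations take place near the box or its preimage, hence in $\{|u|<3/4\}$.
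\end{proof}

\section{Renormalization and the reproduction of periodic tubes}\label{s.ren}

We now prove Theorem \ref{t.viral}. We insert the model along a torus surrounding the core of the given tube. The coordinate $\theta$ of the model runs around the meridian, and $\xi$ runs along the core. The single symbol $\mathsf W$ will make the new tube go exactly once along the old one.

Work in the coordinates $(z,v)$ of the tube. After a small perturbation we may assume that, for $|v|\le3/4$,
\[
f(z,v)=(z+p/q,\ e^{2\pi i/q^2}v),
\]
where $p,q$ are coprime and $q$ is as large as we like. The constants in $O(\cdot)$ below depend only on the isotopy of Proposition \ref{p.key}.

\subsection{Inserting the model}
Choose integers $j,r$ with $jp-rq=1$ and $0\le j<q$. On $E$ put
\[
\varphi=\frac\theta q+\frac{j\xi}{q^2},\qquad
\pi(u,\xi,\theta)=\Big(\frac\xi q,\ \big(\tfrac12+\tfrac uq\big)e^{2\pi i\varphi}\Big).
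\]
The map $\pi$ covers a thin shell in the tube. The matrices $q\,D\pi$ and their inverses are bounded independently of $q$. Consider the following translations of $(\xi,\theta)$:
\[
e_z=(q,-j),\qquad e_\varphi=(0,q),\qquad\tau=(p,-r).
\]
The first two generate the deck group of $\pi$. The third increases $\varphi$ by $q^{-2}$ and satisfies $f\circ\pi=\pi\circ\tau$. Since $jp-rq=1$, the translations $\tau$ and $e_z$ generate $\ZZ^2$.

Let $(\hat F^t)_{t\in[0,1]}$ be the lifted isotopy from the identity to $\hat F_0$. Fix a smooth function $\chi:\RR\to[0,1]$, equal to $0$ on $(-\infty,1/3]$ and to $1$ on $[2/3,\infty)$, and put
\[
\Xi(e)=\hat F^{\chi(\varphi(e))}(e).
\]
Since $d\varphi=O(1/q)$, this is a diffeomorphism of $E$ for large $q$. It commutes with $e_z$ and moves points by $O(1)$.

The map $\tau^{-1}\Xi\tau$ is given by the same formula with $\varphi+q^{-2}$ in place of $\varphi$. So $\Xi\tau\Xi^{-1}$ is $O(q^{-2})$-close to $\tau$ in the $C^1$-topology. It equals $\tau$ outside $\{1/4<\varphi<3/4\}$ and near $u=\pm1$. Define $f_1$ by
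\[
f_1\circ\pi=\pi\circ\Xi\tau\Xi^{-1}\quad\text{on }\{0\le\varphi\le1\},
\]
and $f_1=f$ outside the shell. For large $q$, it is as close to $f$ as we wish.

\subsection{The return map of a perturbation}
Fix such a $q$, and let $E'=\{-1/8\le\varphi\le9/8\}\subset E$. The map $\Psi_{f_1}=\pi\circ\Xi$ on $E'$ conjugates $\tau$ to $f_1$. For $g$ near $f_1$ there is an $e_z$-invariant immersion $\Psi_g:E'\to M$, depending continuously on $g$, such that
\[
g\circ\Psi_g=\Psi_g\circ\tau
\]
wherever both sides are defined. To construct it, interpolate on the first fundamental band of $\tau$ between $\pi$ near its lower boundary and $g\pi\tau^{-1}$ near its upper boundary. Then extend by finitely many iterations.

For $|\varphi(e)|\le1/10$ we have $\Psi_{f_1}(e+e_\varphi)=\Psi_{f_1}(\hat F_0(e))$. So for $g$ near $f_1$ and $|u|\le0.9$, the equation
\begin{equation}\label{e.return}
\Psi_g(e+e_\varphi)=\Psi_g(\hat F_g(e))
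\end{equation}
defines a map $\hat F_g$ close to $\hat F_0$. By local uniqueness it commutes with $\tau$ and $e_z$. It therefore extends to a $\ZZ^2$-equivariant map and descends to a map $F_g$. After cutting $F_g$ off to the identity in $\{|u|>0.8\}$, we get a diffeomorphism of $N$ that depends continuously on $g$.

Let $\cU$ be a neighborhood of $f_1$ on which $F_g\in\cV$. We take it so small that, in the region $\{-1/20\le\varphi\le21/20,\ |u|\le0.8\}$, the only identifications made by $\Psi_g$ are those generated by $e_z$ and \eqref{e.return}. This holds for $f_1$ and is an open condition.

Let $g\in\cU$, and let $\Phi$ be given by Proposition \ref{p.key} for $F_g$. Let $\hat\Phi$ be its lift close to the identity, and put
\[
\Xi'=\id+\chi(\varphi)(\hat\Phi-\id).
\]
Define $g'$ by $g'\circ\Psi_g=\Psi_g\circ\Xi'\tau\Xi'^{-1}$ on $\{1/4<\varphi<3/4\}$, and $g'=g$ elsewhere. Then $g'\to g$ as $\Phi\to\id$, and $g'=g$ outside the tube. The map $\Psi=\Psi_g\circ\Xi'$ conjugates $\tau$ to $g'$, and it satisfies \eqref{e.return} with $\hat F'=\hat F_g\circ\hat\Phi$ in place of $\hat F_g$. It remains to find the periodic tube of $g'$.

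\subsection{The new tube}
Let $\hat U\subset E$ be the preimage of the union of the $k$ tubes $F'^i(U)$. It is invariant under $\ZZ^2$ and under the map
\[
S(e)=\hat F'(e-e_\varphi),
\]
which commutes with $\ZZ^2$ and decreases $\varphi$ by $1+O(1/q)$. We have $\Psi\circ S=\Psi$ near $\{\varphi=1\}$. Hence $\Psi$ induces an embedding
\[
\hat U/\langle S,e_z\rangle\longrightarrow V
\]
that conjugates $\tau$ to $g'$.

By (P1), each $F'^i(U)$ has exactly one lift in each cell. Let $\hat U_0$ be the lift of $U$ in the cell $0$. By (P2), every component of $\hat U$ is $S^m(\hat U_0)$ for exactly one $m\in\ZZ$, and $S^k$ moves each component to the next cell. So $\hat U/\langle S\rangle$ is identified with $\hat U_0$.

Use on $\hat U_0$ the lifted coordinates $(s,v)\in\RR\times\DD$ of the periodic tube $U$, with the origin of $s$ chosen so that $0\le\theta\le1$ at $(0,0)$. The translation $(0,1)\in\ZZ^2$ acts as $s\mapsto s+1$. The composition of $S^k$ with the translation $(-1,0)$ preserves $\hat U_0$ and covers $F'^k$. It is therefore of the form
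\[
(s,v)\mapsto(s-D,v),\qquad D\in\mathbb Q,\quad D=kq+O(k).
\]
Thus, modulo $S$, the translation $(1,0)$ acts as $s\mapsto s+D$. It follows that $e_z$ acts as $s\mapsto s+qD-j$, and $\tau$ acts as $s\mapsto s+pD-r$. Both act trivially on $v$. So
\[
\hat U/\langle S,e_z\rangle=\big(\RR/(qD-j)\ZZ\big)\times\DD,
\]
and $\tau$ is a rational rotation of the first factor. With the normalized coordinate $s/(qD-j)$, we obtain a periodic tube $\iota'$ of $g'$.

Finally, we compare this coordinate with $z$. For $0\le s<qD-j$, write $s=nD+s'$ with $0\le n\le q$ and $0\le s'<D$. Modulo $S$, the point $(s,v)$ is the translate of $(s',v)$ by $(n,0)$. This translate lies in the cell $n$, and by (P3) it satisfies $|\varphi|\le4k$ when $q$ is large. At most $5k$ applications of $S^{\pm1}$ bring it into $\{-1/20\le\varphi\le21/20\}$, and by (P2) they change its cell by at most $6$. In that region $\Psi$ is close to $\pi\circ\Xi$. So the image point has
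\[
z=\frac nq+O(1/q)=\frac s{qD-j}+O(1/q).
\]
The constant depends only on the model, and not on $g$ or $k$. Since $q$ could be chosen arbitrarily large at the outset, the error is at most $\varepsilon$. This proves Theorem \ref{t.viral}, and with it Theorems \ref{t.local} and \ref{t.main}.\qed

\begin{thebibliography}{BCVW}

\bibitem[AK]{AK} D. V. Anosov and A. B. Katok, \emph{New examples in smooth ergodic theory. Ergodic diffeomorphisms}, Trans. Moscow Math. Soc. {\bf 23} (1970), 1--35.

\bibitem[BGH]{BGH} P. Berger, N. Gourmelon and M. Helfter, \emph{Every diffeomorphism is a total renormalization of a close to identity map}, arXiv:2210.09064.

\bibitem[Bo]{Bo} C. Bonatti, \emph{Towards a global view of dynamical systems, for the $C^1$-topology}, Ergod. Th. \& Dynam. Sys. {\bf 31} (2011), 959--993.

\bibitem[BC]{BC} C. Bonatti and S. Crovisier, \emph{R\'ecurrence et g\'en\'ericit\'e}, Invent. Math. {\bf 158} (2004), 33--104.

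\bibitem[BCVW]{BCVW} C. Bonatti, S. Crovisier, G. Vago and A. Wilkinson, \emph{Local density of diffeomorphisms with large centralizers}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 41} (2008), 925--954.

\bibitem[BD$_1$]{BD1} C. Bonatti and L. J. D\'\i az, \emph{Persistent nonhyperbolic transitive diffeomorphisms}, Ann. of Math. {\bf 143} (1996), 357--396.

\bibitem[BD$_2$]{BD2} C. Bonatti and L. J. D\'\i az, \emph{On maximal transitive sets of generic diffeomorphisms}, Publ. Math. IH\'ES {\bf 96} (2002), 171--197.

\bibitem[BS$_1$]{BS1} C. Bonatti and K. Shinohara, \emph{Flexible periodic points}, Ergod. Th. \& Dynam. Sys. {\bf 35} (2015), 1394--1422.

\bibitem[BS$_2$]{BS2} C. Bonatti and K. Shinohara, \emph{Aperiodic chain recurrence classes of $C^1$-generic diffeomorphisms}, arXiv preprint (2022).

\bibitem[Co]{Co} C. Conley, \emph{Isolated invariant sets and the Morse index}, CBMS Regional Conference Series in Mathematics {\bf 38}, AMS, 1978.

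\bibitem[Cr]{Cr} S. Crovisier, \emph{Dynamics of $C^1$-diffeomorphisms: global description and prospects for classification}, Proceedings of the ICM 2014, arXiv:1405.0305.

\bibitem[DLS]{DLS} A. Delshams, R. de la Llave and T. M. Seara, \emph{Geometric properties of the scattering map of a normally hyperbolic invariant manifold}, Adv. Math. {\bf 217} (2008), 1096--1153.

\bibitem[Fr]{Fr} J. Franks, \emph{Necessary conditions for stability of diffeomorphisms}, Trans. Amer. Math. Soc. {\bf 158} (1971), 301--308.

\bibitem[He]{He} M. Herman, \emph{Sur la conjugaison diff\'erentiable des diff\'eomorphismes du cercle \`a des rotations}, Publ. Math. IH\'ES {\bf 49} (1979), 5--233.

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. {\bf 583}, Springer, 1977.

\bibitem[Ke]{Ke} A. Kechris, \emph{Classical descriptive set theory}, Graduate Texts in Math. {\bf 156}, Springer, 1995.

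\bibitem[Ma]{Ma} R. Ma\~n\'e, \emph{An ergodic closing lemma}, Ann. of Math. {\bf 116} (1982), 503--540.

\bibitem[RT]{RT} D. Ruelle and F. Takens, \emph{On the nature of turbulence}, Comm. Math. Phys. {\bf 20} (1971), 167--192.

\bibitem[To]{To} S. Tomizawa, \emph{Infinitely many attracting periodic circles in higher dimensions}, arXiv:2604.09441.

\bibitem[Wh]{Wh} J. V. Whittaker, \emph{A mountain-climbing problem}, Canad. J. Math. {\bf 18} (1966), 873--882.

\bibitem[Yo]{Yo} J.-C. Yoccoz, \emph{Conjugaison diff\'erentiable des diff\'eomorphismes du cercle dont le nombre de rotation v\'erifie une condition diophantienne}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 17} (1984), 333--359.

\end{thebibliography}
\end{document}
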